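# Invariant exceptional collections on smooth projective toric varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective split toric variety, over any field, has a full exceptional collection that is permuted by the automorphism group of its fan. It follows that every smooth projective toric variety over an arbitrary field, split or not, has a full exceptional collection, and that its geometric Grothendieck group is a permutation Galois module. This answers questions of Ballard–Duncan–McFaddin and of Merkurjev–Panin. We deduce Stapledon's permutation conjecture in equivariant Ehrhart theory for polytopes with an invariant projective boundary triangulation. We also show that this conjecture fails in general, and we prove his integrality conjecture.

## 1. Introduction

Let a finite group $G$ act on a lattice polytope $P$, with linear part $\rho$. Let $\chi_{mP}$ be the permutation character on the lattice points of $mP$. Stapledon [S1] defines $\varphi[t]$ by
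$$\sum_{m\ge0}\chi_{mP}\,t^m=\frac{\varphi[t]}{(1-t)\det(I-\rho t)}.$$
He conjectures that $\varphi[1]$ is a permutation character whenever $\varphi[t]$ is effective [S1, Conjecture 12.2]. In the motivating case, $\varphi[1]$ is the character of the cohomology of a smooth projective toric variety $X$. One wants to know what the group permutes. This has been asked at three levels of increasing strength.

**Cohomology.** Stanley asked whether $H^*(X,\mathbb C)$ is a permutation representation. Stembridge [Ste] proved this for Weyl fans, and Browder [Br] for proper actions of cyclic groups. Gui, Qin, Shen and Xiong [GQSX] recently proved it for all smooth projective $X$.

**Integral K-theory.** Merkurjev and Panin [MP] proved that $K_0(X)$ is a direct summand of a permutation module. They asked whether it is itself a permutation module.

**Derived categories.** Kawamata [Ka] constructed full exceptional collections over $\mathbb C$, but his construction does not respect symmetries. Ballard, Duncan and McFaddin [BDM1, Question 1.1] asked whether every smooth projective toric variety over an arbitrary field has a full exceptional collection. They showed that this amounts to finding Galois-stable collections.

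Stable collections were known for surfaces and Fano threefolds [BDM1, X], for centrally symmetric Fano varieties [BDM2], and for Weyl fans of type $A$ [CT]. The recent preprint [F] treats toric Fano varieties and answers the question of Merkurjev and Panin for their forms. We settle the general case.

**Theorem A.** *Let $X$ be a smooth projective split toric variety with fan $\Sigma$ over any field $k$. Then $D^b(X)$ has a full exceptional collection whose members have endomorphism algebra $k$ and are permuted, up to isomorphism, by $\operatorname{Aut}(\Sigma)$.*

*Over $\mathbb C$, the same holds for the toric Deligne–Mumford stack of a projective simplicial fan with a marked lattice vector on each ray, and for the group preserving these data.*

**Corollary B.** *Let $X'$ be a smooth projective variety over a field $k$ that becomes toric over the separable closure $k^s$.*

1. *$D^b(X')$ has a full exceptional collection, whose endomorphism algebras are division algebras $D_1,\dots,D_l$. In particular $K_q(X')\cong\bigoplus_iK_q(D_i)$ for all $q$.*
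2. *$K_0(X'_{k^s})$ has a $\mathbb Z$-basis permuted by $\operatorname{Gal}(k^s/k)$.*

Of the four conjectures in [S1], Conjectures 12.1 and 12.4 are now known to be false [Cl, S2]. We settle the other two.

**Theorem C.**

1. *Suppose $G$ acts linearly, $0$ is interior to $P$, and $\partial P$ has an invariant lattice triangulation whose fan is projective. Then $\varphi[1]$ is the permutation character of $G$ on a full exceptional collection.*
2. *There is a pair $(P,G)$ for which $\varphi[t]$ is effective but $\varphi[1]$ is not a permutation character.*
3. *For all $(P,G)$ and all $g\in G$, the number $\varphi[1](g)$ is a positive integer* [S1, Conjecture 12.3].

We do not claim that the collections in Theorem A are strong or consist of sheaves.

**Method.** Mirror symmetry predicts one exceptional object for each critical point of a Morse potential. As in [GQSX], we use an invariant potential near the tropical limit together with Roberts' invariant Morsification [Ro]. From it we build a Hamiltonian whose flow is gradient-like and homogeneous at infinity. This step removes the spurious critical points that occur for non-Fano varieties.

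We then let two associated contact flows act on sheaves, using Tamarkin's extra variable [Ta]. Their long-time behaviour splits the category into invariant pieces, one for each orbit of critical points. A limit argument in the spirit of [NS] shows that each piece is semisimple.

## 2. Sheaf-theoretic tools

### 2.1. The coherent–constructible correspondence

Let $N$ be a lattice of rank $d\ge1$ with dual $M$. Let $\Sigma$ be a complete projective simplicial fan with marked vectors $v_1,\dots,v_n\in N$ on its rays. Let $G\subset GL(N)$ be the finite group preserving these data. We write $i\in\sigma$ for $v_i\in\sigma$.

Put $\mathbb T=M_{\mathbb R}/2\pi M$, so that $T^*\mathbb T=\mathbb T\times N_{\mathbb R}$ has coordinates $(\theta,p)$. Put $\theta_i=\langle\theta,v_i\rangle$ and
$$\Lambda^+=\bigcup_{\sigma}\{\theta_i\equiv0\ \ \forall i\in\sigma\}\times\sigma,\qquad \Lambda^-=\bigcup_{\sigma}\{\theta_i\equiv\pi\ \ \forall i\in\sigma\}\times\sigma .$$
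Let $\mathcal C$ be the category of bounded $\mathbb R$-constructible complexes of $k$-vector spaces on $\mathbb T$ with microsupport $SS\subset\Lambda^+$.

We use the following theorem.

> In both settings of Theorem A there is an equivalence $D^b(X)\simeq\mathcal C$ that commutes with the action of each element of $G$.

The functor and its functoriality in the fan are due to Bondal, Fang–Liu–Treumann–Zaslow [FLTZ] and Treumann [Tr]. The equivalence is proved over $\mathbb C$ in [Z, Ku], with stacks included in [Ku], and over any coefficient ring in [BH, Theorem C].

The last reference treats all quasi-coherent complexes. Finite-dimensional stalks correspond to finite-dimensional $\operatorname{RHom}$ from all compact objects, which singles out $D^b(X)$. Our sign convention differs from the usual one by $\theta\mapsto-\theta$.

### 2.2. Microsupport

For a manifold $Y$, a *sheaf* means an object of the unbounded derived category $D(Y)$, with its usual enhancement. All functors are derived. Microsupports are called *disjoint* if they are disjoint in the cosphere bundle $S^*Y$.

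We use the standard estimates for $SS$ under proper direct images, inverse images, $\otimes$ and $\mathcal Hom$ [KS, §5.4, Corollaries 6.4.4–6.4.5]. The microsupport of a sum or product lies in the closure of the union of the microsupports. The results we quote from [KS] hold for unbounded complexes; see [RS, JT, Kuo].

If $A$ is constructible and $SS(A)$, $SS(B)$ are disjoint, then $\mathcal Hom(A,B)=\mathcal Hom(A,k_Y)\otimes B$ [KS, Proposition 5.4.14]. This gives:

**(S)** For constructible $A$, the functor $\operatorname{RHom}(A,-)$ commutes with direct sums of sheaves whose supports lie in a fixed compact set and whose microsupports lie in a fixed closed set disjoint from $SS(A)$.

We also use sheaf quantization [GKS, Proposition 3.2, Theorem 3.7, Remark 3.9]. A homogeneous Hamiltonian isotopy $\phi_s$ of $T^*Y\setminus0$, possibly with several parameters, has a unique quantizing kernel. The kernel has proper support and defines autoequivalences $\Phi_s$ of $D(Y)$, with $\Phi_0=\mathrm{id}$ and $SS(\Phi_sA)=\phi_sSS(A)$ in $S^*Y$.

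If $\phi_s$ is the flow of $h$, the $\Phi_sA$ are the slices of one sheaf on $Y\times\mathbb R$, whose nonzero covectors are $(\phi_sz,-h(z)\,ds)$ for $z\in SS(A)\setminus 0$. By uniqueness, $\Phi_s$ commutes with diffeomorphisms of $Y$ preserving $h$.

A *family* is a sheaf $\mathcal A$ on $Y\times\mathbb R$ whose microsupport contains no nonzero covector with zero $T^*Y$-component. Its *microsupport at $r$* is the projection to $T^*Y$ of the part of $SS(\mathcal A)$ over $r$.

**Lemma 2.1.** *Let $\mathcal A,\mathcal B$ be families, with $\operatorname{supp}\mathcal B$ proper over $\mathbb R$. Suppose their microsupports at $r$ are disjoint for all $r$ in an interval. Then the complexes $\operatorname{RHom}(\mathcal A_r,\mathcal B_r)$, for $r$ in that interval, are isomorphic, naturally in $\mathcal A$ and $\mathcal B$.*

*Proof.* By properness we may take the interval open. Over it, $SS\,\mathcal Hom(\mathcal A,\mathcal B)\subset SS(\mathcal B)-SS(\mathcal A)$, and this set has no nonzero covector with zero $T^*Y$-component. So the direct image of $\mathcal Hom(\mathcal A,\mathcal B)$ to the interval is constant. Each slice is non-characteristic for $\mathcal B$, so the costalk at $r$ is $\operatorname{RHom}(\mathcal A_r,\mathcal B_r)[-1]$. ∎

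The next lemma records the usual continuation maps; compare [Kuo].

**Lemma 2.2.** *Let $h$ be a homogeneous Hamiltonian with complete flow, with $h\ge0$ on $SS(A)$. For $a>0$ there is an exact triangle $C\to A\to\Phi_aA$, natural in $A$. Moreover $\operatorname{RHom}(C,B)=0$ in each of the following cases.*

1. *$B$ has compact support, and $\phi_sSS(A)$ is disjoint from $SS(B)$ for $0\le s\le a$.*
2. *$h$ is supported over a compact subset of $Y$ and vanishes near $SS(B)$ in $S^*Y$.*

*Proof.* Let $\mathcal A$ be the family $(\Phi_sA)$, and let $q:Y\times\mathbb R\to Y$ be the projection. The covectors of $\mathcal A$ have $ds$-component $\le0$. The microlocal Morse lemma on the lines $\{y\}\times\mathbb R$ therefore gives $q_!(\mathcal A_{[0,a]})\cong A$. Put $C=q_!(\mathcal A_{[0,a)})$.

We have $\operatorname{RHom}(C,B)=\operatorname{RHom}(k_{[0,a)},\mathcal H)$, where $\mathcal H$ is the direct image of $\mathcal Hom(\mathcal A,q^!B)$ to $\mathbb R$. This vanishes if $\mathcal H$ is constant near $[0,a]$. In case 1, it is constant by the proof of Lemma 2.1.

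In case 2, $C$ is supported in the given compact set, so we may cut off $B$ and assume it has compact support. By [KS, Corollary 6.4.5], each covector of $\mathcal H$ is a limit of values $h(z_n)$, where $z_n\in T^*Y$ and $z_n'\in SS(B)$ satisfy $z_n-z_n'\to0$ in a local chart. Along a subsequence, either $z_n$ tends to the zero section, or its direction tends to a point of $SS(B)$. In both cases $h(z_n)\to0$. Hence $\mathcal H$ is constant. ∎

For open $\Omega\subset S^*Y$, let $D(Y;\Omega)$ be the Verdier quotient of $D(Y)$ by the sheaves whose microsupport misses $\Omega$.

**Lemma 2.3.** *Let $u:A\to A'$ be a morphism, and let $z_1,\dots,z_l\in S^*Y$ be distinct. Suppose that near each $z_i$, the set $SS(A)\cup SS(A')$ lies in a smooth Legendrian. Then there are a neighbourhood $\Omega$ of these points and a morphism $v:A'\to A$ in $D(Y;\Omega)$ with $uvu=u$.*

*Proof.* After quantizing a generic compactly supported contact isotopy, we may assume that the $z_i$ have distinct base points and that each Legendrian is locally the conormal of a hypersurface $S_i$.

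In the localization at $z_i$, both $A$ and $A'$ are isomorphic to constant complexes on $S_i$ [KS, Proposition 6.6.1]. Morphisms between such objects are morphisms in $D(k)$ [KS, Theorem 6.1.2]. In $D(k)$ the equation $uvu=u$ can always be solved. So it can be solved in $D(Y;\Omega_i)$ for all small neighbourhoods $\Omega_i$ of $z_i$.

Choose open balls $U_i$ with disjoint closures around the base points, with $\Omega_i$ lying over $U_i$. Put $\Omega=\bigcup\Omega_i$. Then $A\cong\bigoplus_iA_{U_i}$ naturally in $D(Y;\Omega)$, and $(-)_{U_i}$ defines a functor $D(Y;\Omega_i)\to D(Y;\Omega)$. Take $v$ to be the sum of the images of the local solutions. ∎

## 3. A gradient-like Hamiltonian

Write each $p\in N_{\mathbb R}$ uniquely as $\sum\beta_i(p)v_i$, with coefficients $\beta_i(p)\ge0$ supported on a cone. Put
$$f_0(\theta,p)=\sum_i\beta_i(p)\cos\theta_i .$$
Fix a $G$-invariant Euclidean norm with all $|v_i|\le1$, so that $\sum\beta_i(p)\ge|p|$. The Hamiltonian field of a function $H$ is $\dot\theta=\partial_pH$, $\dot p=-\partial_\theta H$.

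**Proposition 3.1.** *There is a constant $C_0$ with the following property. For every $\delta>0$ there are smooth $G$-invariant real functions $f,H$ on $T^*\mathbb T$, homogeneous of degree one for $|p|\ge2$, such that the Hamiltonian field $V$ of $H$ satisfies:*

1. *For $|p|\ge2$, we have $|f-f_0|\le\frac\delta2|p|$, $\ Vf\ge\frac12|p|$ and $|\partial_\theta H|\le C_0|p|$.*
2. *$V$ has finitely many zeros, and $Vf>0$ elsewhere. Near each zero, $V$ is the gradient of $f$ for some metric, and the zero is a nondegenerate critical point of $f$ of index $d$.*
3. *Zeros with the same value of $H$ lie in the same $G$-orbit.*

*Proof.* **Step 1: smoothing the coordinates $\beta_i$.** Since $\Sigma$ is projective, there are $G$-invariant weights $w_i>0$ such that $\sum w_i\beta_i$ is strictly convex with respect to $\Sigma$. Thus $\beta(p)$ is the unique minimizer of $\sum w_ia_i$ on the polyhedron $\{a\ge0:\sum a_iv_i=p\}$.

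For $\lambda>0$ and $y\in M_{\mathbb R}$, set
$$a_i=e^{\langle y,v_i\rangle-\lambda w_i},\qquad p=\sum a_iv_i .$$
The map $y\mapsto p$ is the gradient of a superlinear function with positive definite Hessian $\mathsf B=\sum a_i\,v_i\otimes v_i$. So it is a diffeomorphism, and we regard $a$ as a function of $p$.

By Lagrange multipliers, $a(p)$ minimizes $\sum w_ia_i+\lambda^{-1}\sum(a_i\log a_i-a_i)$ on the same polyhedron. Hence $a\to\beta$ locally uniformly as $\lambda\to\infty$.

The derivative is $Da_i[v]=a_i\langle\mathsf B^{-1}v,v_i\rangle$. Cramer's rule and the Cauchy–Binet formula give
$$Da[v]=\sum_I\nu_I\,c_I(v),\qquad \nu_I=\frac{\det(v_I)^2\prod_{i\in I}a_i}{\det\mathsf B},\qquad\sum_I\nu_I=1 .$$
Here $I$ runs over the index sets of bases of $N_{\mathbb R}$, and $c_I(v)\in\mathbb R^n$ is the coefficient vector of $v$ in the basis $I$. In particular $Da$ is bounded independently of $\lambda$.

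We claim that, locally uniformly as $\lambda\to\infty$,
$$a_j\,(Da[v_j]-e_j)\to0. \tag{3.1}$$
Let $p\to p_0$ as $\lambda\to\infty$, and let $\sigma$ be the smallest cone containing $p_0$. If $j\notin\sigma$, then $a_j\to0$ and the claim is clear.

Suppose $j\in\sigma$. If $j\in I$, then $c_I(v_j)=e_j$. If $j\notin I$, then $v_j$ is not in the span of the $v_i$ with $i\in I\cap\sigma$. So some $i\in I\setminus\sigma$ can be exchanged for $j$, which gives $\nu_I=O(a_i/a_j)\to0$. This proves (3.1). Summing over $j$ also gives $Da[p]-a\to0$.

**Step 2: homogenization.** Let $r$ be a smooth positive function of $|p|$, equal to $1$ for $|p|\le1$ and to $|p|$ for $|p|\ge2$. Put
$$\tilde a(p)=r\,a(p/r),\qquad W=\sum_i\tilde a_i(p)\,e^{\sqrt{-1}\,\theta_i},\qquad f=\operatorname{Re}W,\qquad H=-\operatorname{Im}W .$$
Direct calculation gives
$$Vf=\sum_{i,j}\tilde a_j\,D\tilde a_i[v_j]\,\cos(\theta_i-\theta_j).$$
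Also $D\tilde a[v]=Da[v]+dr(v)\,(a-Da[p/r])$, with $a$ and $Da$ evaluated at $p/r$.

By Step 1, uniformly on $|p|\ge1$ as $\lambda\to\infty$,
$$\tilde a=\beta+o(1)|p|,\qquad Vf=\sum\beta_i+o(1)|p| .$$
So for large $\lambda$ the inequalities in part 1 hold on $|p|\ge1$, with $C_0$ independent of $\delta$.

**Step 3: Morsification.** On $|p|<1$, the function $W$ is holomorphic in $\zeta=y+\sqrt{-1}\,\theta$. Wherever $W$ is holomorphic, the Cauchy–Riemann equations show that $V$ is given by $\dot y=\mathsf B^{-1}\partial_yf$ and $\dot\theta=\mathsf B^{-1}\partial_\theta f$. So $V$ is a gradient of $f$ there. The critical points of $W$ in $|p|<1$ form a compact analytic subset of a complex algebraic torus, hence a finite set.

Let $q$ be the complexification of a positive definite invariant quadratic form on $M_{\mathbb R}$. Suppose $x$ is a critical point with Milnor number $\mu>1$. Add $\eta\chi\,q(\zeta-\zeta(x))$ to $W$, where $\chi$ is a cutoff with small support, equal to $1$ near $x$ and invariant under the stabilizer of $x$. Make the corresponding change at each point of the orbit of $x$.

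For small generic $\eta$, the point $x$ becomes nondegenerate. The other new critical points near $x$ have total Milnor number $\mu-1$, and $Vf>0$ persists on $\operatorname{supp}d\chi$. After finitely many such steps, $W$ is holomorphic and Morse near every zero of $V$. This gives part 2.

Finally, adding small imaginary constants near the orbits, with the same kind of cutoff, gives part 3. ∎

## 4. Two contact flows

Fix $\delta\le\frac12$ with $\delta C_0\le\frac14$, and take $f,H,V$ from Proposition 3.1. From now on, "zero" means a zero of $V$. On the *band* $\{|p|\ge2,\ |f|\le\delta|p|\}$ we have
$$V(f/|p|)\ge\tfrac12-\delta C_0\ge\tfrac14. \tag{4.1}$$

Choose a $G$-invariant function $J$, supported in $|p|<2$, that vanishes at each zero and whose Hamiltonian field $V_J$ equals $p\,\partial_p$ there. For small $\varepsilon>0$ put
$$Z=p\,\partial_p-V_J,\qquad V^\pm=\pm V-\varepsilon Z,\qquad H^\pm=\pm H+\varepsilon J .$$

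There is a constant $C$ with $|Zf|,|ZH|\le C\cdot Vf$ everywhere. Indeed, near a zero, $Zf$ and $ZH$ vanish to second order, while $Vf$ is comparable to the squared distance. At infinity, all three functions are homogeneous.

So for small $\varepsilon$ we have $\pm V^\pm f\ge\frac12Vf$. Along any orbit segment of $V^\pm$ it follows that
$$|\Delta H|\le2C\varepsilon\,|\Delta f|. \tag{4.2}$$

Let $\overline{T^*\mathbb T}$ be the fibrewise radial compactification. The flows of $V^\pm$ extend to it. Fix $R>\max_{|p|\le2}|f|$. Let $A^\pm$ be the closure of $\{\pm f\ge\max(R,\delta|p|)\}$, and let $Q$ be the closure of the complement of $A^+\cup A^-$. These sets have the following properties.

**(A1)** We have $\pm f_0/|p|>0$ on $A^\pm$. The points at infinity of $\Lambda^\pm$ lie in $A^\pm$. The sets $A^\pm$ miss $p=0$ and are stable under $p\mapsto ap$ for $1\le a\le\infty$.

**(A2)** The flow of $V^\pm$ carries $A^\pm$ into itself in forward time, and $A^\mp$ into itself in backward time.

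**(A3)** No orbit at infinity stays in $Q$ for longer than time $4$. Every backward half-orbit contained in $Q$ lies in $\{|p|\le R_1\}$, with $R_1\ge2$ independent of $\varepsilon$.

Property (A1) follows from Proposition 3.1(1). Property (A2) follows from (4.1) and the monotonicity of $f$.

For (A3), note that the part of $Q$ with $|p|>\max(2,R/\delta)$ lies in the band or in its boundary at infinity. By (4.1), an orbit stays there for time at most $8\delta\le4$. During that time $\log|p|$ changes at rate at most $C_0+1$.

Let $c_1<\dots<c_m$ be the values of $H$ at the zeros, and let $\gamma>0$ be a lower bound for their gaps. Put $f_1=1+\max_{|p|\le R_1}|f|$. We now fix $\varepsilon$ so small that
$$4C\varepsilon f_1<\gamma/10,\qquad\varepsilon\max|J|<\gamma/10,$$
and that each zero is hyperbolic for $V^\pm$ with $d$ unstable directions. By (4.2):

**(A4)** Along an orbit segment of $V^\pm$ with $|f|\le f_1$ at both ends, $H$ changes by less than $\gamma/10$.

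Now let $Y=\mathbb T\times\mathbb R$, with cotangent coordinates $(\theta,t;\xi,\tau)$. The formula $p=\xi/\tau$ identifies the half $\{\tau\ge0\}$ of $S^*Y$ with $\overline{T^*\mathbb T}\times\mathbb R$. Let $T_b$ denote translation by $b$ in $t$. The functions
$$h^\pm=|\tau|\,H^\pm(\theta,\xi/|\tau|)-\varepsilon t\tau$$
are smooth, homogeneous and $G$-invariant on $T^*Y\setminus0$. Their flows $\phi^\pm_s$ are complete and preserve the sign of $\tau$. On $\{\tau\ge0\}$ they cover the flows of $V^\pm$, with
$$\dot t=(H^\pm-p\,\partial_pH^\pm)-\varepsilon t .$$
The bracket has compact support. Hence a bound on $|t|$ at time $0$ gives a bound for all positive times. The same is true for $\tau<0$.

Over each zero $x$ there is a hyperbolic fixed point $x^\pm=(x,\pm H(x)/\varepsilon)$, with a $d$-dimensional unstable manifold. The contact form $\alpha=dt+p\,d\theta$ satisfies $(\phi_s^\pm)^*\alpha=e^{-\varepsilon s}\alpha$. For $w$ tangent to the unstable manifold,
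$$\alpha(w)=e^{-\varepsilon s}\alpha(D\phi^\pm_{-s}w)\to0\qquad(s\to\infty).$$
So this manifold is Legendrian. Applying $\alpha$ to the generator of the flow shows that $\varepsilon t=H^\pm$ on it.

Let $L^\pm$ be the set of points whose backward $\phi^\pm$-orbit lies over $Q$ and has bounded $t$-coordinate. The equation for $\dot t$ makes this bound uniform, so $L^\pm$ is compact.

By (A3) and the monotonicity of $f$, each such backward orbit converges to some $x^\pm$. Write $L^\pm=\bigsqcup_xL_x^\pm$ accordingly. By (A2), $L^\pm$ misses $A^\mp\times\mathbb R$. Put $b_j=2c_j/\varepsilon$.

**Lemma 4.1.**

1. *Let $S\subset\{\tau\ge0\}$ miss $A^\mp\times\mathbb R$, with $t$ bounded on $S\cap\{\tau>0\}$. For each neighbourhood $U$ of $L^\pm$, we have $\phi^\pm_s(S)\subset(A^\pm\times\mathbb R)\cup U$ for all large $s$.*
2. *If $H(x)=c_j$, then $L_x^+$ lies in the open set*
$$U_j=\{\tau>0,\ |f|<f_1,\ |H-c_j|<\gamma/5,\ |\varepsilon t-c_j|<\gamma/5\}.$$
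3. *The set $L^+\cap T_bL^-$ is empty unless $b=b_j$ for some $j$. In that case it equals $\{x^+:H(x)=c_j\}$.*
4. *Near each $x^+$, the set $L^+$ is a smooth Legendrian.*

*Proof.* (1) Otherwise there are arbitrarily long orbit segments that start in $S$ and end outside $(A^\pm\times\mathbb R)\cup U$. By (A2), they lie over $Q$. By (A3), the long ones lie in $\tau>0$, so $t$ is uniformly bounded on them. Any limit point of their endpoints lies in $L^\pm$, a contradiction.

(2) This follows from (A3), (A4) and $\varepsilon t=H+\varepsilon J$.

(3) Suppose $z\in T^*\mathbb T$ lies under both $L^+_x$ and $L^-_{x'}$. By (A4), $|H(x)-H(x')|<\gamma$. So $x$ and $x'$ lie in one $G$-orbit, and $f(x)=f(x')$.

On the other hand $f(x)\le f(z)\le f(x')$, with equality throughout only if $z=x=x'$. The only point of $L^\pm$ over $x$ is $x^\pm$, and the claim follows.

(4) Let $z\in L^+_{x'}$ be close to $x^+$. As in (3), $f(x')=f(x)$. So the total change of $f$ along the backward orbit of $z$ is $f(z)-f(x)$, which is small. Leaving a fixed neighbourhood of $x$ requires a definite change of $f$. Hence $z$ lies on the local unstable manifold of $x^+$. ∎

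## 5. Projecting the microsupport onto $\Lambda^+$

The flows above need not preserve $\Lambda^\pm$. The following construction corrects this. It is a family version of the twisted polytope sheaves of [FLTZ, Z].

**Proposition 5.1.** *There is an exact functor $\Pi:D(\mathbb T)\to D(\mathbb T)$, with a left adjoint $\Pi^L$, such that:*

1. *$SS(\Pi E)\subset\Lambda^+$ and $SS(\Pi^LF)\subset\Lambda^-$ for all $E,F$, and $\Pi^L$ preserves constructibility.*
2. *If $SS(E)\subset\{f_0\ge0\}$, then $E$ and $\Pi E$ are slices of a family whose microsupport at every parameter lies in $\{f_0\ge0\}$.*
3. *If $SS(E)\subset\Lambda^+$, then $\Pi E\cong E$, naturally in $E$.*

*Proof.* **A planar region.** Let $\omega$ be the $4\pi$-periodic function with $\omega(z)=-z$ on $[-\pi,\pi]$ and $\omega(z)=z-2\pi$ on $[\pi,3\pi]$. Let $\kappa:\mathbb R\to[0,1]$ be smooth, equal to $0$ near $r=0$ and to $1$ near $r=1$. Put
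$$\Gamma=\{(x,y,r):y-x\le\kappa(r)\,\omega(x+y)\}\subset\mathbb R^3 .$$
The nonzero covectors in $SS(k_\Gamma)$ lie over $\partial\Gamma$ and have the form
$$\mu\,dx-\mu'\,dy+\lambda\kappa'\omega\,dr,\qquad\mu=\lambda(1+\kappa\omega'),\quad\mu'=\lambda(1-\kappa\omega'),\quad\lambda>0 .$$
At a corner of $\omega$, the number $\omega'$ ranges over $[-1,1]$. We claim that
$$\mu'\cos y\ge\mu\cos x. \tag{5.1}$$
Up to translating $x$ and $y$ by the same multiple of $2\pi$, the boundary has two kinds of segments, each parametrized by $|z|\le\pi/2$.

* Where $\omega'=-1$, we have $x=(1+\kappa)z$ and $y=(1-\kappa)z$. Here $\mu'\ge\mu\ge0$ and $\cos y\ge\max(0,\cos x)$.
* Where $\omega'=1$, we have $x=\pi+(1-\kappa)z$ and $y=\pi+(1+\kappa)z$. Here $\mu\ge\mu'\ge0$ and $\cos x\le\min(0,\cos y)$.

Both cases give (5.1), and it follows at the corners by linearity. The same formulas show that, when $\kappa=1$,
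$$\mu>0\Rightarrow x\equiv\pi,\qquad\mu'>0\Rightarrow y\equiv0. \tag{5.2}$$

**The kernel.** Let $\Gamma_\sigma\subset M_{\mathbb R}\times M_{\mathbb R}\times\mathbb R$ be the set where $(\theta_i,\theta_i',r)\in\Gamma$ for all $i\in\sigma$. Form the complex of restriction maps, with simplicial signs,
$$k_{\Gamma_{\{0\}}}\to\bigoplus_{\dim\sigma=1}k_{\Gamma_\sigma}\to\dots\to\bigoplus_{\dim\sigma=d}k_{\Gamma_\sigma},$$
with the last term in degree $0$. Let $\Delta$ be the simplicial sphere of $\Sigma$. Each stalk is the augmented cochain complex of the subcomplex $\Delta_I$ induced on $I=\{i:(\theta_i,\theta_i',r)\in\Gamma\}$.

Suppose some nonzero $\ell\in M_{\mathbb R}$ satisfies
$$\{i:\langle\ell,v_i\rangle<0\}\subset I\subset\{i:\langle\ell,v_i\rangle\le0\}.$$
Shrinking the coordinates $\beta_i$ for $i\notin I$ deformation retracts the set $\{\ell\le0\}\setminus\Delta_{I^c}$ onto $\Delta_I$. That set is a hemisphere with part of its equator removed. So $\Delta_I$ is contractible and the stalk vanishes.

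This applies when $\kappa=0$ and $\theta'\ne\theta$, with $\ell=\theta'-\theta$. It also applies when $|\theta'-\theta|$ is large: since $\omega$ is bounded, any limit direction of an unbounded sequence with fixed $I$ serves as $\ell$.

The complex descends to the quotient by the diagonal action of $2\pi M$, where its support is proper over $\mathbb R$. Let $\mathcal K$ be its direct image on $\mathbb T\times\mathbb T\times\mathbb R$. Its slice $\mathcal K_0$ is the constant sheaf on the diagonal, and its slice $\mathcal K_1$ is constructible.

The vectors $v_i$ for $i\in\sigma$ are linearly independent. So every covector of $\mathcal K$ has the form
$$\Big(\sum_{i\in\sigma}\mu_iv_i,\ -\sum_{i\in\sigma}\mu_i'v_i,\ \kappa'\sum_{i\in\sigma}\lambda_i\,\omega(\theta_i+\theta_i')\Big) \tag{5.3}$$
for some cone $\sigma$, with each $(\mu_i,\mu_i',\lambda_i)$ as above.

**The functor.** With $q_1,q_2$ the projections, define
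$$\Pi E=q_{2*}\mathcal Hom(\mathcal K_1,q_1^!E),\qquad\Pi^LF=q_{1!}(\mathcal K_1\otimes q_2^{-1}F).$$
By (5.2), $SS(\mathcal K_1)\subset\Lambda^-\times(\Lambda^+)^a$, where $a$ denotes the antipode. Part 1 follows from [KS, Corollary 6.4.5].

For part 2, define $\tilde E$ on $\mathbb T\times\mathbb R$ by the formula for $\Pi$, with $\mathcal K$ in place of $\mathcal K_1$. Normalize the shift so that its slices at $0$ and $1$ are $E$ and $\Pi E$.

Consider a covector (5.3) whose first component lies in $SS(E)$. Suppose its second component vanishes. Then for each $i\in\sigma$ we have $\kappa=1$, $\mu_i>0$ and $\theta_i\equiv\pi$. Since $f_0\ge0$ on $SS(E)$, this forces $\sigma=\{0\}$, so the whole covector vanishes.

The non-characteristic estimate therefore applies, and $\tilde E$ is a family. Its microsupport at $r$ consists of points $(\theta',\sum\mu_i'v_i)$ with $(\theta,\sum\mu_iv_i)\in SS(E)$. By (5.1), these satisfy $f_0\ge0$.

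For part 3, suppose $SS(E)\subset\Lambda^+$. Where $\kappa<1$, we have $\mu_i>0$ for $i\in\sigma$. Hence $\theta_i\equiv0$, which forces $\theta'_i=\theta_i$ and $\omega(\theta_i+\theta_i')=0$. Where $\kappa=1$, we have $\kappa'=0$. So all $dr$-components vanish, and $\tilde E$ is constant in $r$. ∎

In particular, whenever $SS(E)\subset\Lambda^+$, there is a natural isomorphism
$$\operatorname{RHom}(\Pi^LF,E)\cong\operatorname{RHom}(F,E). \tag{5.4}$$

## 6. An invariant semiorthogonal decomposition

Let $\Phi_s^\pm$ quantize $\phi_s^\pm$. A *test sheaf* is a constructible sheaf $F$ on $\mathbb T$ with $SS(F)\subset\Lambda^-$. For $r\ge0$ and $b\in\mathbb R$ put
$$F_{r,b}=T_b\,\Phi_r^-(F\boxtimes k_{[0,\infty)}).$$
Its microsupport lies in $\{\tau\ge0\}$.

A sheaf $\mathcal E$ on $Y$ is *admissible* if it has compact support and its microsupport misses $A^-\times\mathbb R$. No condition is imposed on $\tau<0$. Two sheaves are *homotopic* if they are slices of a properly supported family whose microsupport at every parameter misses $A^-\times\mathbb R$.

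For $E$ on $\mathbb T$, put $\iota E=E\boxtimes k_{\{0\}}$. By (A1), this is admissible when $SS(E)\subset\{f_0\ge0\}$.

Let $\mathcal E$ be admissible and let $b\notin\{b_1,\dots,b_m\}$. By Lemma 4.1(1) and (3), $F_{r,b}$ and $\Phi_s^+\mathcal E$ have disjoint microsupports for all large $r$ and $s$. This holds uniformly in $F$, and locally uniformly in $b$ and along homotopies.

Put $b_0=-\infty$ and $b_{m+1}=\infty$. For $0\le j\le m$ define
$$B_j(F,\mathcal E)=\operatorname{RHom}(F_{r,b},\Phi_s^+\mathcal E),\qquad b_j<b<b_{j+1},\quad r,s\gg0 .$$
By Lemma 2.1, this is independent of the choices up to natural isomorphism. Lemma 2.2 for $h=\tau$ gives natural maps
$$B_m\to B_{m-1}\to\dots\to B_0 .$$
These maps also exist in families, so homotopic sheaves give isomorphic diagrams.

Suppose $SS(E)\subset\Lambda^+$ and $|b|$ is large. Then $F_{r,b}$ and $\Phi^+_s\iota E$ have disjoint microsupports for *all* $r,s\ge0$. In $\tau>0$ this follows from the bound on $t$. In $\tau=0$, the first microsupport lies over $A^-$ and the second avoids $A^-$. Taking $r=s=0$ gives
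$$B_0(F,\iota E)\cong\operatorname{RHom}(F,E),\qquad B_m(F,\iota E)=0. \tag{6.1}$$

If $E\in\mathcal C$, then $B_j(F,\iota E)$ has finite total dimension. Indeed, the functor $\mathsf V\mapsto B_j(F,\iota E\otimes\mathsf V)$ on $D(k)$ commutes with sums, by (S) applied after moving $T_b\Phi_r^-$ to the other side. So it equals $B_j(F,\iota E)\otimes\mathsf V$. It also commutes with products, because $E$ is constructible. This forces finite dimension.

Define the *spectrum*
$$\operatorname{Sp}(\mathcal E)=\{j:\ B_j(F,\mathcal E)\to B_{j-1}(F,\mathcal E)\text{ is not invertible for some test sheaf }F\}.$$
For $I\subset\{1,\dots,m\}$, let $\mathcal C_I$ consist of the $E\in\mathcal C$ with $\operatorname{Sp}(\iota E)\subset I$. It is a thick subcategory. It is $G$-stable, because $h^\pm$ and $\Lambda^\pm$ are $G$-invariant.

**Proposition 6.1.** *There is a semiorthogonal decomposition $\mathcal C=\langle\mathcal C_{\{1\}},\dots,\mathcal C_{\{m\}}\rangle$.*

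*Proof.* Fix $1\le j<m$. It suffices to show that $\operatorname{Hom}(\mathcal C_{>j},\mathcal C_{\le j})=0$, and that each $E\in\mathcal C$ lies in a triangle $E'\to E\to E''$ with $E'\in\mathcal C_{>j}$ and $E''\in\mathcal C_{\le j}$. Indeed, if $E\in\mathcal C_{\le j+1}$, then $E'\in\mathcal C_{\{j+1\}}$, so we can induct.

**Orthogonality.** Let $u:E'\to E''$, with $E'\in\mathcal C_{>j}$ and $E''\in\mathcal C_{\le j}$. The map $B_j\to B_0$ is invertible on $\iota E'$, while $B_j\cong B_m=0$ on $\iota E''$. By naturality, $u$ induces zero on $B_0(F,-)$ for every test sheaf $F$. Take $F=\Pi^LE'$. Then (6.1) and (5.4) give $u=0$.

**Cutting.** Let $E\in\mathcal C$. Choose $s$ so large that $\mathcal E=\Phi_s^+\iota E$ satisfies
$$SS(\mathcal E)\cap\{\tau\ge0\}\subset(A^+\times\mathbb R)\cup\bigcup_lU_l .$$
Put $a=(c_j+c_{j+1})/(2\varepsilon)$, and consider the triangle
$$\mathcal E'=\mathcal E_{t>a}\to\mathcal E\to\mathcal E''=\mathcal E_{t\le a}.$$

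No $U_l$ meets $t=a$. So at $t=a$, every nonzero covector of $\mathcal E$ with $\tau\ge0$ lies over $A^+$, and in particular has $\xi\ne0$. The tensor product estimate therefore applies. It says that cutting only adds nonpositive multiples of $dt$ to covectors at $t=a$.

Within $\tau\ge0$, this scales $p$ outwards, which preserves $A^+$. Thus $\mathcal E'$ and $\mathcal E''$ are admissible, and in $\tau\ge0$,
$$SS(\mathcal E')\subset(A^+\times\mathbb R)\cup\bigcup_{l>j}U_l,\qquad SS(\mathcal E'')\subset(A^+\times\mathbb R)\cup\bigcup_{l\le j}U_l. \tag{6.2}$$

Let $l\le j$. By (A2) and (A4), the forward orbit of $SS(\mathcal E')$ avoids a fixed neighbourhood of the points $x^+$ with $H(x)=c_l$.

By Lemma 4.1(1) and (3), for large $r$ and $s'$, the sheaves $F_{r,b}$ and $\Phi^+_{s'}\mathcal E'$ then have disjoint microsupports for all $b$ in any given compact subinterval of $(b_{l-1},b_{l+1})$. Lemma 2.2(1) gives $l\notin\operatorname{Sp}(\mathcal E')$. The same argument applies to $\mathcal E''$ for $l>j$. Hence
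$$\operatorname{Sp}(\mathcal E')\subset\{l>j\},\qquad\operatorname{Sp}(\mathcal E'')\subset\{l\le j\}.$$

**Returning to $\mathbb T$.** Let $\mathrm{pr}:Y\to\mathbb T$ be the projection. We claim that any admissible $\mathcal G$ is homotopic to $\iota\,\mathrm{pr}_*\mathcal G$.

Push $\mathcal G\boxtimes k_{\mathbb R}$ forward by $(\theta,t,r)\mapsto(\theta,\kappa(r)t,r)$, with $\kappa$ as in §5. A covector $(\xi,\tau,\nu)$ of the result satisfies $(\xi,\kappa\tau)\in SS(\mathcal G)$ at some $(\theta,t)$, with $\nu=-\kappa't\tau$. So the result is a family. It avoids $A^-$, because $A^-$ is stable under outward scaling. This proves the claim.

By (6.2) and (A1), $\mathrm{pr}_*\mathcal E'$ and $\mathrm{pr}_*\mathcal E''$ have microsupport in $\{f_0\ge0\}$. Put
$$E'=\Pi\,\mathrm{pr}_*\mathcal E',\qquad E''=\Pi\,\mathrm{pr}_*\mathcal E''.$$
By the claim and Proposition 5.1(2), $\iota E'$ and $\iota E''$ have the same diagrams $B_\bullet$ as $\mathcal E'$ and $\mathcal E''$.

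For any $F\in D(\mathbb T)$,
$$\operatorname{RHom}(F,\Pi\,\mathrm{pr}_*\Phi_s^+\iota E)=\operatorname{RHom}(\mathrm{pr}^{-1}\Pi^LF,\Phi_s^+\iota E).$$
The microsupport of $\mathrm{pr}^{-1}\Pi^LF$ lies at infinity over $A^-$. So by Lemma 2.1 the right side is independent of $s\ge0$, naturally in $F$. Yoneda's lemma gives $\Pi\,\mathrm{pr}_*\mathcal E\cong\Pi E\cong E$. We obtain a triangle $E'\to E\to E''$ with the required spectra.

**Constructibility.** We have $B_j(F,\iota E'')\cong B_m(F,\iota E'')=0$. Hence, for every test sheaf $F$,
$$\operatorname{RHom}(F,E')\cong B_0(F,\iota E')\cong B_j(F,\iota E')\cong B_j(F,\iota E),$$
which has finite total dimension. By (5.4), $\operatorname{RHom}(F,E')$ has finite total dimension for every constructible $F$.

Since $SS(E')\subset\Lambda^+$, the sheaf $E'$ is locally constant on the cells of a finite triangulation. Taking $F=k_U$ for the open stars $U$ shows that its stalks have finite total dimension. So $E'$ lies in $\mathcal C$, and therefore so does $E''$. ∎

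## 7. The pieces are semisimple

**Proposition 7.1.** *For every morphism $u:E\to E'$ in $\mathcal C_{\{j\}}$, there is a morphism $v:E'\to E$ with $uvu=u$.*

*Proof.* **A limit object.** Put $\mathcal E_n=\Phi_n^+\iota E$ for $n\in\mathbb N$. Each $\mathcal E_n$ has compact support. Outside a fixed range of $t$, its microsupport lies in $\tau=0$, so there it is constant in $t$ and hence zero. Thus the supports lie in one compact set.

Define
$$\mathcal E_\infty=\operatorname{Cone}\Big(\bigoplus_n\mathcal E_n\to\prod_n\mathcal E_n\Big).$$
Define $\mathcal E'_n$, $\mathcal E'_\infty$ and $u_\infty:\mathcal E_\infty\to\mathcal E'_\infty$ in the same way.

Discarding finitely many $n$ does not change these cones. So by Lemma 4.1(1), their microsupports in $\tau\ge0$ lie in $(A^+\times\mathbb R)\cup L^+$.

Let $O=\{x^+:H(x)=c_j\}$. By Lemmas 4.1(4) and 2.3, there are a neighbourhood $\Omega$ of $O$ and a morphism $v_\infty$ in $D(Y;\Omega)$ with
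$$u_\infty v_\infty u_\infty=u_\infty .$$
Shrink $\Omega$ so that it lies in $\tau>0$ and misses $A^\pm\times\mathbb R$.

**Localizing the test objects.** Choose a smooth function $\chi:S^*Y\to[0,1]$, compactly supported in $\Omega$ and equal to $1$ near $O$. Put $h=\tau\chi\ge0$. For $\kappa\in[0,1]$, let $\psi_\kappa$ be the time-$2\eta$ flow of $(1-\kappa)h+\kappa\tau$. Then $\psi_1=T_{2\eta}$, and every $\psi_\kappa$ preserves $A^\pm\times\mathbb R$.

We claim that for small $\eta>0$,
$$\psi_\kappa(T_{b_j-\eta}L^-)\cap L^+=\varnothing\qquad\text{for all }\kappa\in[0,1]. \tag{7.1}$$
As $\eta\to0$, any intersection points approach $T_{b_j}L^-\cap L^+=O$. Near $O$ we have $\psi_\kappa=T_{2\eta}$. So such points would lie in $T_{b_j+\eta}L^-\cap L^+$, which is empty.

Fix such an $\eta$, and take $r$ large. For a test sheaf $F$, put $F^\flat=F_{r,b_j-\eta}$. Lemma 2.2 for $h$ gives a natural triangle
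$$C(F)\to F^\flat\to F^\sharp,$$
where $F^\sharp$ is the image of $F^\flat$ under the quantization of $\psi_0$.

By (7.1) and Lemma 4.1(1), we can choose $r$ and $n_0$, independently of $F$, so that every $\psi_\kappa SS(F^\flat)$ is disjoint from the closure of $\bigcup_{n\ge n_0}\big(SS(\mathcal E_n)\cup SS(\mathcal E_n')\big)$.

Since $\operatorname{Sp}(\iota E)\subset\{j\}$, Lemma 2.1 and (6.1) give, for $n\ge n_0$,
$$\operatorname{RHom}(F^\sharp,\mathcal E_n)\cong B_j(F,\iota E)=0,$$
$$\operatorname{RHom}(F^\flat,\mathcal E_n)\cong B_{j-1}(F,\iota E)\cong\operatorname{RHom}(F,E).$$
The same holds for $E'$, compatibly with $u$.

Both $F^\flat$ and $F^\sharp$ are images of a constructible sheaf under quantized isotopies. So by (S), $\operatorname{RHom}$ from either of them commutes with $\bigoplus_{n\ge n_0}\mathcal E_n$. It also commutes with products.

Put $\mathsf R=\prod_nk\big/\bigoplus_nk$. Since $\operatorname{Hom}(F,E)$ is finite-dimensional, we obtain
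$$\operatorname{Hom}(C(F),\mathcal E_\infty)\cong\operatorname{Hom}(F^\flat,\mathcal E_\infty)\cong\operatorname{Hom}(F,E)\otimes\mathsf R. \tag{7.2}$$
This is natural in $F$, and it identifies the action of $u_\infty$ with $u\otimes1$.

**Conclusion.** By Lemma 2.2(2), the functor $\operatorname{Hom}(C(F),-)$ factors through $D(Y;\Omega)$. So by (7.2), $v_\infty$ induces maps
$$w_F:\operatorname{Hom}(F,E')\otimes\mathsf R\to\operatorname{Hom}(F,E)\otimes\mathsf R,$$
natural in $F$, with $(u\otimes1)\,w_F\,(u\otimes1)=u\otimes1$.

Choose a linear form $\ell:\mathsf R\to k$ with $\ell(1)=1$, and put $v_F(e)=(1\otimes\ell)\,w_F(e\otimes1)$. The maps $v_F:\operatorname{Hom}(F,E')\to\operatorname{Hom}(F,E)$ are natural in $F$ and satisfy $uv_Fu=u$.

Now take $F=\Pi^LF'$ with $F'\in\mathcal C$. By (5.4) and Yoneda's lemma, these maps come from a morphism $v:E'\to E$ with $uvu=u$. ∎

## 8. Proofs of Theorem A and Corollary B

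*Proof of Theorem A.* The category $\mathcal C\simeq D^b(X)$ is Hom-finite and idempotent complete. So every object of $\mathcal C_{\{j\}}$ is a finite sum of indecomposables.

Let $u$ be a nonzero morphism between indecomposables of $\mathcal C_{\{j\}}$, and take $v$ from Proposition 7.1. Then $uv$ and $vu$ are nonzero idempotents, so $u$ is invertible.

A nonzero bounded complex is not isomorphic to a nontrivial shift of itself. Hence each indecomposable of $\mathcal C_{\{j\}}$ has a division algebra of endomorphisms and no self-extensions. Two indecomposables that are not shifts of each other are completely orthogonal.

Choose one indecomposable from each shift class in each $\mathcal C_{\{j\}}$, and order them by $j$. By Proposition 6.1, their classes form a basis of $K_0(X)$. So there are finitely many of them, and they form a full exceptional collection.

The group $G$ permutes the shift classes. The stabilizer of a class acts on it through a homomorphism to $\mathbb Z$, which is trivial because $G$ is finite. So the representatives can be chosen to be permuted by $G$.

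If $k$ is algebraically closed, all the endomorphism algebras equal $k$, and the Euler form on $K_0(X)$ is unimodular. For a split smooth projective toric variety, $K_0$ and its Euler form do not change under field extension, because the variety is cellular. So the form is unimodular over every $k$. In our basis it is triangular, with diagonal entries $\dim_k\operatorname{End}(E_i)$. These entries must therefore all be $1$. ∎

*Proof of Corollary B.* Write $X'_{k^s}\cong X_{k^s}$ with $X$ split over $k$, and extend the collection of Theorem A to $k^s$.

By Demazure [De], $\operatorname{Aut}(X)$ is generated by its identity component and $\operatorname{Aut}(\Sigma)$. Exceptional objects are rigid, so the identity component fixes their isomorphism classes. Thus every automorphism of $X_{k^s}$ permutes the collection.

The Galois action coming from $X$ fixes each member. The action coming from $X'$ differs from it by automorphisms, so it permutes the collection. This proves part 2.

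All these data are defined over a finite Galois extension $L/k$. The descent theorem of [BDM1, §2] states that a Galois-stable full exceptional collection on $X'_L$ yields a full exceptional collection on $X'$, with division algebras as endomorphism algebras. The formula for $K_q$ follows from additivity of K-theory. ∎

## 9. Proof of Theorem C

**Part 1.** Regard $P$ as a polytope in $N_{\mathbb R}$. Let $\Sigma$ be the fan of the triangulation, marked by its vertices $v_i$, and let $\mathcal X$ be the associated stack over $\mathbb C$. By Theorem A, it suffices to show that $\varphi[1]$ is the character of $K_0(\mathcal X)\otimes\mathbb C$.

By Borisov and Horja [BoH], this ring is the quotient of $\mathbb C[R_1^{\pm1},\dots,R_n^{\pm1}]$ by the following elements:

* $\prod_{i\in I}(1-R_i)$, for $I$ not contained in a cone;
* $\prod_iR_i^{\langle\ell,v_i\rangle}-1$, for $\ell\in M$.

Its points are $R_i=e^{2\pi\sqrt{-1}\,\beta_i(v)}$, where $v\in N$ runs over the lattice points with all $\beta_i(v)<1$.

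Let $S_v$ be the Stanley–Reisner ring of the closed star of the smallest cone containing $v$. In the coordinates $x_i=\log\big(R_ie^{-2\pi\sqrt{-1}\,\beta_i(v)}\big)$, the local ring at $v$ is
$$\bar S_v=S_v\Big/\Big(\sum_i\langle\ell,v_i\rangle x_i:\ \ell\in M\Big).$$
These identifications respect the action of $G$.

Each $p\in N$ is uniquely of the form $v+\sum n_iv_i$, where $\prod x_i^{n_i}$ is a nonzero monomial of $S_v$. Also $p\in mP$ if and only if $\sum\beta_i(p)\le m$. So $(1-t)\sum\chi_{mP}t^m$ is the graded character of $\bigoplus_vS_v$, with $S_v$ shifted up by $\lceil\sum\beta_i(v)\rceil$.

Each $S_v$ is Cohen–Macaulay, hence free over $\operatorname{Sym}M_{\mathbb C}$, and $M_{\mathbb C}\cong N_{\mathbb C}$ as representations. Therefore $\varphi[t]$ is the graded character of $\bigoplus_v\bar S_v$. Setting $t=1$ finishes the proof.

**Part 2.** The cone over a free join is the product of the cones, so $\varphi[t]$ is multiplicative under free joins. For the unit square, $\varphi[t]$ equals $1+t$ at the identity, and $(1+t^2)/(1+t)$ at the reflection $x\mapsto1-x$.

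Let $D=(\mathbb Z/2)\wr(\mathbb Z/2)$ act on the free join of two unit squares, by these reflections and the swap. The values of $\varphi[t]$ are:

| Elements of $D$ | Value of $\varphi[t]$ |
|---|---|
| identity | $(1+t)^2$ |
| four noncentral involutions | $1+t^2$ |
| central involution | $(1+t^2)^2/(1+t)^2$ |
| two elements of order $4$ | $(1+t^4)/(1+t^2)$ |

Join this polytope with two copies of $[0,2]$ and with $\operatorname{conv}\{0,e_1,e_2,(1,1,2)\}$, all carrying the trivial action. Call the result $P_1$. This multiplies the table by $(1+t)^2(1+t^2)$, so $\varphi_{P_1}[t]$ is a polynomial of degree $6$.

Its values at $t=1$ are $32,16,8,8$. Their inner product with the linear character whose kernel is cyclic of order $4$ is $(32-64+24)/8=-1$. So $\varphi_{P_1}[1]$ is not a character of $D$.

Now let $G=D\times\langle z\rangle$, where $z$ has order $15$ and acts trivially on $P_1$. Let $G$ act faithfully on $\mathbb Z^2\otimes\mathbb Z[\zeta_{15}]\cong\mathbb Z^{16}$, with $D$ acting by signed permutations and $z$ by $\zeta_{15}$. Choose a full-dimensional invariant lattice polytope $P_2$ in this lattice. Let $P$ be the free join of $P_1$ and $aP_2$, where $a$ is a large multiple of $60$.

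All fixed polytopes of $aP_2$ are lattice polytopes, so $\varphi_{aP_2}[t]$ is a polynomial of degree at most $16$ [S1, Lemma 7.1]. At the identity, its coefficients in degrees $1,\dots,16$ are asymptotic to positive multiples of $a^{16}$. At every other element, they are $O(a^{15})$.

The same estimates then hold for the coefficients of $\varphi_P[t]$ in degrees $1,\dots,22$. So for large $a$ these coefficients have positive inner product with every irreducible character. Hence $\varphi_P[t]$ is effective.

For $g\in D$, the eigenvalues of $zg$ on $\mathbb Z^{16}$ have order $15$, $30$ or $60$. None of these is a prime power, so
$$\varphi_{aP_2}[1](zg)=\det(1-zg)=1 .$$
Suppose $\varphi_P[1]$ were the character of a $G$-set $S$. Since $z$ and $g$ have coprime orders,
$$\varphi_{P_1}[1](g)=|S^{zg}|=|(S^z)^g| .$$
Then $\varphi_{P_1}[1]$ would be a character of $D$, a contradiction.

**Part 3.** Let $L$ be the lattice of rank $\dim P+1$ in which $P$ lies at height one. Let $e$ be the operator of averaging over $\langle g\rangle$. The fixed polytope $P_g=eP$ is a lattice polytope for the lattice $eL$. Let $\mathrm{Vol}\in\mathbb Z_{>0}$ be its normalized volume in that lattice.

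Counting lattice points of the sublattice $L^g\subset eL$ in the cone over $P_g$ gives, as $t\to1^-$,
$$\sum_m\chi_{mP}(g)\,t^m\sim\frac{\mathrm{Vol}}{[eL:L^g]\,(1-t)^{\dim P_g+1}} .$$
Hence
$$\varphi[1](g)=\mathrm{Vol}\cdot\frac{\det(1-g\mid L/L^g)}{[eL:L^g]} .$$
The determinant is the order of the group $L/(L^g+(1-g)L)$. The operator $e$ maps this group onto $eL/L^g$. So the fraction is a positive integer. ∎
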